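\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\def\hf{\mathcal{F}}
\def\hg{\mathcal{G}}
\def\ha{\mathcal{A}}
\def\hk{\mathcal{K}}
\def\he{\mathcal{E}}
\def\up{^{\uparrow}}
\def\bp{\mathbf{p}}

\begin{document}
\title{\bf\Large On Unions of Hypergraphs with Fixed Matching Numbers and Multicolorings of Kneser Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\hf_1,\ldots,\hf_r$ be $k$-graphs on $[n]$ with matching numbers at most $s_1,\ldots,s_r$. We determine the maximum size of their union for $n\geq \sum s_i+Ck\max s_i$. This range is best possible up to the absolute constant $C$. For intersecting families we answer a question of Erd\H{o}s from 1973 for all $r\leq n-100k$, that is, to within $O(k)$ of the chromatic number of the Kneser graph. We also consider Stahl's conjecture that the $(qk-d)$-fold chromatic number of the Kneser graph equals $qn-2d$ for $0\leq d<k$. We prove it for all $n$ and $q$ when $d\leq k/50$, and up to an additive error $O(k)$ in all other cases. The proofs use no topology.
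\end{abstract}

\section{Introduction}

Let $k\geq 2$ and $[n]=\{1,\ldots,n\}$. A $k$-graph on $[n]$ is a family $\hf\subset\binom{[n]}{k}$, and its members are called edges. Its matching number $\nu(\hf)$ is the size of a largest set of pairwise disjoint edges. We call $\hf$ intersecting if $\nu(\hf)\leq 1$. By the Erd\H{o}s--Ko--Rado Theorem \cite{EKR}, an intersecting $k$-graph on $n\geq 2k$ vertices has at most $\binom{n-1}{k-1}$ edges.

\begin{prob}\label{pr}
Given $n,k,s_1,\ldots,s_r$, determine the maximum of $|\hf_1\cup\cdots\cup\hf_r|$ over all $\hf_1,\ldots,\hf_r\subset\binom{[n]}{k}$ with $\nu(\hf_i)\leq s_i$.
\end{prob}

This contains two problems of Erd\H{o}s. The case $r=1$ is the subject of his Matching Conjecture \cite{E65}. The case $s_1=\cdots=s_r=1$ was raised by him in 1973 \cite{E73}, and again by Kiselev and Kupavskii \cite[Problem 4]{KK1}.

Put $S=s_1+\cdots+s_r$. The natural candidate for the optimal union is
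\[
\he(n,k,S)=\left\{E\in\binom{[n]}{k}\colon E\cap[S]\neq\emptyset\right\},\qquad |\he(n,k,S)|=\binom nk-\binom{n-S}{k}.
\]
Frankl and F\"uredi \cite{FF} showed that it is optimal for two intersecting families when $n>\frac{3+\sqrt5}{2}k$. For a fixed number of intersecting families there is the following result.

\begin{thm}[Ellis, Lifshitz \cite{EL}]
For every $r\geq2$ there is a constant $C(r)$ such that, for $n\geq 2k+C(r)k^{2/3}$, a union of $r$ intersecting $k$-graphs on $[n]$ has at most $|\he(n,k,r)|$ edges.
\end{thm}

In general the union has matching number at most $S$, so results on the Matching Conjecture apply to it.

\begin{thm}[Frankl \cite{F13}]
If $n\geq(2S+1)k-S$, $\hf\subset\binom{[n]}k$ and $\nu(\hf)\leq S$, then $|\hf|\leq|\he(n,k,S)|$.
\end{thm}

This range was recently improved by Cao, Liu and Zhang \cite{CLZ}, and Chi, Sun and Wang \cite{CSW} proved the Matching Conjecture for fixed $k$ and large $S$. However, the matching number of the union carries no information once $S\geq n/k$.

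Problem \ref{pr} remains meaningful for far larger $S$. Let $s=\max s_i$. If $n\leq S+(s+1)(k-1)$, then a complete $k$-graph on at most $(s+1)k-1$ vertices together with $S-s$ stars covers $\binom{[n]}k$. For equal $s_i$ and larger $n$ no covering exists. This was proved by Lov\'asz \cite{L78} for $s=1$ and by Alon, Frankl and Lov\'asz \cite{AFL} for all $s$, in both cases by topological methods.

Our first result solves Problem \ref{pr} down to this barrier, apart from a constant factor in the term $sk$.

\begin{thm}\label{main-1}
Let $\hf_1,\ldots,\hf_r\subset\binom{[n]}k$ satisfy $\nu(\hf_i)\leq s_i\leq s$, where $s\geq1$, and let $S=s_1+\cdots+s_r$. If $n\geq S+4\cdot10^6sk$, then
\begin{align}\label{1-1}
|\hf_1\cup\cdots\cup\hf_r|\leq\binom nk-\binom{n-S}{k},
\end{align}
with equality only if the union is isomorphic to $\he(n,k,S)$.
\end{thm}

For the 1973 problem we obtain a better constant.

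\begin{thm}\label{main-2}
If $n\geq r+100k$, then a union of $r$ intersecting $k$-graphs on $[n]$ has at most $\binom nk-\binom{n-r}k$ edges, with equality only if it is isomorphic to $\he(n,k,r)$.
\end{thm}

Thus for any $n$ and $k$, fewer than $100k$ values of $r$ remain open. The constant $100$ cannot be replaced by $2.3$. Indeed, let $r\geq l=1.15k$ and $n=r+2l$. Fix $l$ disjoint triples, take for each of them the $k$-sets meeting it at least twice, and add the stars of the other $r-l$ vertices. For large $k$ this leaves only $3^k\binom lk<e^{1.55k}<\binom{2l}{k}$ sets uncovered.

We next turn to multiple coverings. The Kneser graph $KG(n,k)$ has vertex set $\binom{[n]}k$, and two sets are adjacent when they are disjoint. Its $t$-fold chromatic number $\chi_t(n,k)$ is the least number of intersecting $k$-graphs on $[n]$, repetitions allowed, that cover every $k$-set at least $t$ times.

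\begin{conj}[Stahl \cite{S76}]\label{stahl}
If $n\geq 2k$, $q\geq1$ and $0\leq d<k$, then
\[
\chi_{qk-d}(n,k)=qn-2d.
\]
\end{conj}

Stahl \cite{S76} proved the upper bound, as well as the cases $d=0$ and $n\leq2k+1$. The case $q=1$ is equivalent to Lov\'asz's theorem. The conjecture is also known for $k\leq3$ \cite{S98}, for $(n,k)=(10,4)$ \cite{KMMOZ}, and for $d<k/(n-2k)$; see \cite{HX} for an account. To our knowledge, in all earlier general lower bounds of the form $qn-c(k)$, the function $c(k)$ is at least quadratic. We confirm the conjecture for a positive proportion of the remainders $d$, with no restriction on $n$ and $q$.

\begin{thm}\label{main-3}
If $n\geq2k$, $q\geq1$ and $0\leq d\leq k/50$, then $\chi_{qk-d}(n,k)=qn-2d$.
\end{thm}

For the other remainders we do not obtain the exact value, but we prove the conjecture asymptotically as $n/k\to\infty$, with an error independent of $n$ and $q$.

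\begin{thm}\label{main-4}
If $n\geq2k$, $q\geq1$ and $0\leq d<k$, then $\chi_{qk-d}(n,k)\geq qn-10^8k$.
\end{thm}

We write $X+v=X\cup\{v\}$, $X-v=X\setminus\{v\}$, and
\[
\hf(v)=\{F-v\colon v\in F\in\hf\},\qquad \hf(\bar v)=\{F\in\hf\colon v\notin F\}.
\]
The family of all subsets of the ground set that contain an edge of $\hf$ is denoted by $\hf\up$.

\begin{definition}
A non-empty $k$-graph $\hf$ is irreducible if $\nu(\hf(\bar v))=\nu(\hf)$ for every vertex $v$.
\end{definition}

Our starting point is the method of Frankl, Liu and Wang \cite{FLW} for hypergraphs with given matching and clique number. In an irreducible $k$-graph with matching number $s$, all members of $\hf(v)$ meet a fixed set of $sk$ vertices. They deduce from this that an irreducible family is not extremal, and then delete vertices one at a time. We follow the same plan for many families at once.

Deleting the center of a star is also a familiar step for Kneser colorings \cite{S98,ABBCI,KK2}. On its own it stops at $n$ of order $k^2$, where optimal colorings without stars exist \cite{KK1}. To get further, we assign approximate centers to the families at every scale, and give each vertex a probability depending on the scale at which it first becomes a center. The use of correlation for unions of intersecting families is due to Kleitman \cite{Kl}, and it was combined with the Kruskal--Katona Theorem in \cite{EL}. Splitting a family into vertices of high degree and a remainder whose measure grows quickly is in the spirit of \cite{KLLM}.

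\section{Some inequalities for monotone and intersecting families}

In this section we collect the tools. For $\bp=(p_v)_{v\in V}$, let $\mu_\bp$ be the distribution of the subset of $V$ that contains each $v$ independently with probability $p_v$. If all $p_v$ equal $x$, we write $\mu_x$ and call the subset $x$-random. Down-sets and up-sets are families closed under taking subsets and supersets, respectively.

\begin{thm}[Harris \cite{H}]\label{harris}
With respect to $\mu_\bp$, two decreasing functions have non-negative covariance. In particular, $\mu_\bp(\bigcap\hg_i)\geq\prod\mu_\bp(\hg_i)$ for down-sets $\hg_i$.
\end{thm}

\begin{thm}[Kruskal--Katona Theorem, Lov\'asz's form \cite{L79}]\label{kk}
If an $l$-graph has $\binom xl$ edges, where $x\geq l$ is real, then for $j\leq l$ at least $\binom xj$ sets of size $j$ are contained in its edges.
\end{thm}

\begin{thm}[Frankl \cite{F87}; in this form Kupavskii, Zakharov \cite{KZ}]\label{div}
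Let $n>2k\geq6$ and let $\hf\subset\binom{[n]}k$ be intersecting. If $|\hf(\bar v)|\geq\binom{n-4}{k-3}$ for every $v$, then
\[
|\hf|\leq\binom{n-1}{k-1}-\binom{n-4}{k-1}+\binom{n-4}{k-3}.
\]
\end{thm}

By \emph{disjoint random parts} of densities $x_1,\ldots,x_j$, where $\sum x_i\leq1$, we mean sets $X_1,\ldots,X_j$ obtained by placing each element independently into at most one of them, into $X_i$ with probability $x_i$.

\begin{lem}\label{power}
Let $\hg\subset 2^V$ be a down-set, $\ha\subset2^V$ an up-set and $j$ a positive integer.

(i) If $jx\leq y\leq1$, then $\mu_y(\hg)\leq\mu_x(\hg)^j$. If $y\leq x^j$, then $\mu_y(\ha)\leq\mu_x(\ha)^j$.

(ii) If $\hg$ contains a proportion $b$ of the $l$-subsets of $V$ and $jl\leq l'\leq|V|$, then it contains a proportion at most $b^j$ of the $l'$-subsets.

(iii) If $X_1,\ldots,X_j$ are disjoint random parts of density $x$, then they all lie in $\hg$ with probability at most $\mu_x(\hg)^j$.
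\end{lem}

\begin{proof}
For (i), consider the union, respectively the intersection, of $j$ independent $x$-random sets. For (ii), extend the union of $j$ independent uniform $l$-sets at random to an $l'$-set. For (iii), the conditional probability that $X_2,\ldots,X_j\in\hg$ is an increasing function of $X_1$. By Theorem \ref{harris} its covariance with the indicator of $X_1\in\hg$ is non-positive, and induction on $j$ applies.
\end{proof}

\begin{lem}\label{growth}
Let $\ha$ be an up-set, $0<x<1$, and let $X$ be $x$-random. If $\mu_x(\ha)\leq\frac1{20}$ and $\Pr[X+v\in\ha]\leq\frac14$ for every $v$, then $x\frac{d}{dx}\mu_x(\ha)\geq\frac32\mu_x(\ha)$.
\end{lem}

\begin{proof}
Put $\mu=\mu_x(\ha)$ and $I_v=\Pr[X+v\in\ha,\ X-v\notin\ha]\leq\frac14$. Let $\hat f(T)$ be the $x$-biased Fourier coefficients of the indicator of $\ha$. We use the standard identities (see \cite[Section 8.4]{OD})
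\[
\frac{d\mu}{dx}=\sum_vI_v,\qquad \hat f(\{v\})^2=x(1-x)I_v^2,\qquad \sum_T|T|\hat f(T)^2=x(1-x)\sum_vI_v.
\]
Together with Parseval's identity they give
\[
2\mu(1-\mu)=2\sum_{T\neq\emptyset}\hat f(T)^2\leq\sum_T|T|\hat f(T)^2+\sum_v\hat f(\{v\})^2\leq\frac54x\frac{d\mu}{dx}.
\]
Since $\frac85\cdot\frac{19}{20}>\frac32$, we are done.
\end{proof}

We also need two consequences of Theorem \ref{div}.

\begin{lem}\label{center}
Let $\hf$ be an intersecting $k$-graph on $[n]$, $0<x<\frac12$, and let $X$ be $x$-random. If $\mu_x(\hf\up)>3x^2$, then $\Pr[X-c\in\hf\up]\leq x^3$ for some $c\in[n]$.
\end{lem}

\begin{proof}
Suppose not. For $N\to\infty$ let $K=\lfloor xN\rfloor$, and consider the intersecting family of all $Y\in\binom{[N]}K$ with $Y\cap[n]\in\hf\up$. Its density tends to $\mu_x(\hf\up)$. The density of its members avoiding $c$ tends to $(1-x)\Pr[X-c\in\hf\up]$ if $c\leq n$, and to $(1-x)\mu_x(\hf\up)$ if $c>n$. These limits exceed $(1-x)x^3=\lim\binom{N-4}{K-3}/\binom NK$. Hence Theorem \ref{div} yields
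\[
\mu_x(\hf\up)\leq x-x(1-x)^3+(1-x)x^3=3x^2-2x^3,
\]
a contradiction.
\end{proof}

\begin{lem}\label{stab}
Let $n>2k\geq6$, let $\hf\subset\binom{[n]}k$ be intersecting, and let $c$ be a vertex of maximum degree. Write $|\hf|=(1-\delta)\binom{n-1}{k-1}$, $|\hf(c)|=(1-b)\binom{n-1}{k-1}$ and $y=n/k$. Then
\[
b\leq\frac{y^2}{(y-1)(y-2)}\,\delta.
\]
\end{lem}

\begin{proof}
Let $\gamma=|\hf(\bar c)|=(b-\delta)\binom{n-1}{k-1}$. The case $\gamma=0$ is clear. If $\gamma\geq\binom{n-4}{k-3}$, then Theorem \ref{div} gives
\[
\delta\geq\frac{(n-k)(n-2k)}{(n-1)(n-2)}\geq\frac{(y-1)(y-2)}{y^2},
\]
which suffices as $b\leq1$.

Otherwise $\gamma=\binom{x}{n-k-1}$ with $n-k-1\leq x\leq n-4$. Apply Theorem \ref{kk} to the complements in $[n]-c$ of the edges of $\hf(\bar c)$. It shows that at least $\binom x{k-1}$ sets of size $k-1$ are missing from $\hf(c)$. As $\binom x{n-k-1}/\binom x{k-1}$ increases with $x$,
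\[
\frac{b-\delta}{b}\leq\frac{\binom{n-4}{k-3}}{\binom{n-4}{k-1}}=\frac{(k-1)(k-2)}{(n-k-1)(n-k-2)}\leq\frac1{y-1}.
\]
Thus $b\leq\frac{y-1}{y-2}\delta$, which is stronger than required.
\end{proof}

\section{The measure of irreducible hypergraphs}

In this section and the next, let
\[
p_0=\frac1{10}\quad\text{if } s=1,\qquad\quad p_0=\frac1{4\cdot10^5s}\quad\text{if } s\geq2.
\]

\begin{lem}\label{tame}
Let $\hf\subset\binom{[n]}k$ be irreducible with $\nu(\hf)=t\leq s$, and let $\hg=2^{[n]}\setminus\hf\up$. There is a set $C_0$ of at most $t$ vertices, called centers, and there are numbers $\tau_c\in(0,p_0]$ for $c\in C_0$, with the following property. Let $0<p\leq p_0$ and $C=\{c\in C_0\colon\tau_c\leq p\}$. Put $p_c=\tau_c^2$ for $c\in C$ and $p_v=p$ for $v\notin C$. Then
\begin{align}\label{3-1}
\mu_\bp(\hg)\geq\left(1-\frac p2\right)^{t-|C|}\prod_{c\in C}(1-\tau_c^2)(1+2^{-k}\tau_c^2).
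\end{align}
\end{lem}

\begin{proof}
Given $C\subset[n]$, a vertex $c\in C$ and an $x$-random subset $X$ of $[n]\setminus C$, define
\[
a(x)=\Pr[X\in\hf\up],\qquad g_c(x)=\Pr[X+c\notin\hf\up].
\]
We shall choose the centers so that, for $p$ and $C$ as in the statement and $u=t-|C|$,
\begin{align}
a(p)&\leq\frac14\sum_{c\in C}\tau_c^2g_c(p)&&\text{if } u=0,\label{3-2}\\
1-a(p)&\geq(1-p/2)^u&&\text{if } u\geq1.\label{3-3}
\end{align}

Let us first check that this is enough. Counting only the sets with at most one element in $C$, we get
\[
\mu_\bp(\hg)\geq\Big(1-a(p)+\sum_{c\in C}\tau_c^2g_c(p)\Big)\prod_{c\in C}(1-\tau_c^2).
\]
Since $\hf$ is irreducible, $\hf(\bar c)$ contains $t$ disjoint edges. If $X$ avoids their union, then $X+c\notin\hf\up$. Therefore
\[
g_c(p)\geq(1-p)^{tk}\geq0.9^k.
\]
Put $\sigma=\sum_{c\in C}\tau_c^2\leq1$. By \eqref{3-2} or \eqref{3-3}, the first factor in the bound for $\mu_\bp(\hg)$ is at least $(1-p/2)^u(1+\frac34\cdot0.9^k\sigma)$. Now \eqref{3-1} follows from
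\[
1+\tfrac34\cdot0.9^k\sigma\geq1+2^{1-k}\sigma\geq\exp(2^{-k}\sigma)\geq\prod_{c\in C}(1+2^{-k}\tau_c^2).
\]
To choose the centers we treat two cases.

\medskip
Case 1. $s=1$.

If $\mu_x(\hf\up)<x/2$ for all $0<x\leq\frac1{10}$, take $C_0=\emptyset$. Otherwise let $\tau$ be the least $x>0$ with $\mu_x(\hf\up)\geq x/2$. It exists because $\mu_x(\hf\up)=O(x^2)$ as $x\to0$. Let $c$ be given by Lemma \ref{center} for $x=\tau$, and put $C_0=\{c\}$ and $\tau_c=\tau$. Then \eqref{3-3} holds by the choice of $\tau$.

It remains to prove \eqref{3-2}, so let $C=\{c\}$. From $\tau/2\leq\tau(1-g_c(\tau))+\tau^3$ we get $g_c(\tau)\leq0.51$. Since $\hf$ is intersecting, taking complements in $[n]-c$ shows that $a(1-x)\leq g_c(x)$ for every $x$. We have $p\leq(1-p)^2$ and $p\leq0.9^{21}\leq(1-\tau)^{\lceil2/\tau\rceil}$. Hence Lemma \ref{power} (i) gives
\[
a(p)\leq g_c(p)^2\qquad\text{and}\qquad a(p)\leq0.51^{2/\tau}\leq\tau^4/16,
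\]
where the last step uses $\tau\leq\frac1{10}$. The geometric mean of these two bounds is \eqref{3-2}.

\medskip
Case 2. $s\geq2$.

For a vertex $v$, let $\theta_v$ be the least $x$ such that an $x$-random $X\subset[n]$ satisfies $\Pr[X+v\in\hf\up]\geq\frac14$. As $k\geq2$, we have $\theta_v>0$. Set
\[
C_0=\left\{c\colon\theta_c\leq\frac1{1000s}\right\},\qquad \tau_c=\frac{\theta_c}{400}.
\]

\begin{claim}\label{extend}
Let $C$ be any subset of $C_0$ with $|C|\leq t+1$. The probability that a $\frac12$-random subset of $[n]\setminus C$ contains $t+1-|C|$ disjoint edges is at most $\frac14\sum_{c\in C}\tau_c^2g_c(\frac1{6s})$.
\end{claim}

\begin{proof}
Fix $c\in C$, and write $\theta=\theta_c$ and $g=g_c(\frac1{6s})$. We have $g_c(\theta)\leq\frac34+|C|\theta\leq\frac45$, so Lemma \ref{power} (i) gives $g\leq\frac54(\frac45)^{1/(6s\theta)}$. Since $s\leq\frac1{1000\theta}$ and $\theta\leq10^{-3}$,
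\[
(4g)^s\leq5^s\left(\frac45\right)^{1/(6\theta)}\leq e^{-1/(30\theta)}\leq\frac{\theta^2}{640000}=\frac{\tau_c^2}4.
\]
Take disjoint random parts $X_0,X_1,\ldots,X_{2s+1}$ of $[n]\setminus C$, where $X_0$ has density $\frac12$ and the others have density $\frac1{6s}$. Call $c$ poor if $X_j+c\notin\hf\up$ for at least $s+1$ indices $j\geq1$. By Lemma \ref{power} (iii), this has probability at most
\[
\binom{2s+1}{s+1}g^{s+1}\leq(4g)^sg\leq\frac14\tau_c^2g.
\]
If no vertex is poor, then each $c\in C$ has at least $s+1\geq|C|$ indices $j\geq1$ with $X_j+c\in\hf\up$. Choosing distinct indices greedily, we find $|C|$ disjoint edges avoiding $X_0$. Then $X_0$ cannot contain $t+1-|C|$ disjoint edges.
\end{proof}

The bound in Claim \ref{extend} is less than $\frac12$. For $|C|=t+1$ the event in question is certain, so $|C_0|\leq t$. For $|C|=t$ the claim implies \eqref{3-2}, because $a$ is increasing and $g_c$ is decreasing.

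To prove \eqref{3-3}, let $\rho=400p\leq\frac1{1000s}$, so that $C=\{c\colon\theta_c\leq\rho\}$. We first show that $a(\rho)<9u\rho$. Take $\lfloor\frac1{2\rho}\rfloor\geq\frac4{9\rho}$ disjoint random parts of $[n]\setminus C$ of density $\rho$, and let $Z$ count those in $\hf\up$. By Lemma \ref{power} (iii) with $j=2$, the corresponding indicators have non-positive covariances, so $\operatorname{Var}Z\leq\mathbb EZ$. If $a(\rho)\geq9u\rho$, then $\mathbb EZ\geq4u$, and Chebyshev's inequality gives
\[
\Pr[Z\leq u]\leq\frac{16}{9\,\mathbb EZ}\leq\frac49.
\]
The union of the parts has density at most $\frac12$, so this contradicts Claim \ref{extend}.

Thus $a(\rho)<9u\rho<\frac1{20}$. Since $\theta_v>\rho$ for all $v\notin C$, Lemma \ref{growth} shows that $a(x)x^{-3/2}$ is non-decreasing on $(0,\rho]$. Hence
\[
a(p)\leq400^{-3/2}\cdot9u\rho=0.45up.
\]
Finally, $up\leq\frac1{10}$ implies $(1-p/2)^u\leq(1+up/2)^{-1}\leq1-0.45up$. This proves \eqref{3-3}.
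\end{proof}

\section{The extremal number for unions}

We first show that a union of irreducible families is never extremal. Theorems \ref{main-1} and \ref{main-2} then follow by deleting vertices.

\begin{lem}\label{irred}
Let $r\geq1$ and let $\hf_1,\ldots,\hf_r\subset\binom{[n]}k$ be irreducible with $\nu(\hf_i)=s_i\leq s$. If $m=n-S\geq10k/p_0$, then more than $\binom mk$ sets of size $k$ lie in none of the $\hf_i$.
\end{lem}

\begin{proof}
Suppose the contrary. Let $\hg_i=2^{[n]}\setminus\hf_i\up$ and $\hk=\bigcap\hg_i$. Since $\hk$ is a down-set, Theorem \ref{kk} implies
\begin{align}\label{4-1}
\left|\hk\cap\binom{[n]}j\right|\leq\binom mj\qquad\text{for all } j\geq k.
\end{align}

Apply Lemma \ref{tame} to each $\hf_i$. For a vertex $v$, let $\tau(v)$ be the least of the numbers $\tau_v$ over the families that have $v$ as a center, and let $\tau(v)=\infty$ if there are none. The function $N(x)=|\{v\colon\tau(v)>x\}|$ is non-increasing and right-continuous, and $m\leq N(x)\leq n$.

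Put $D=mp_0\geq10k$, and let $p$ be the least $x>0$ with $xN(x)\geq D$. Then $p\leq p_0$. Moreover $xN(x)<D$ for $x<p$, and so $pN(p)=D$. Write $N=N(p)$ and $R=\{v\colon\tau(v)\leq p\}$, so that $|R|=n-N$. Define
\[
p_v=\tau(v)^2\quad(v\in R),\qquad\quad p_v=p\quad(v\notin R).
\]
Although $R$ may contain almost all vertices, its total weight is small:
\begin{align}\label{4-2}
\sum_{v\in R}p_v\leq\int_0^p2xN(x)\,dx\leq2pD\leq\frac D5.
\end{align}

Let $\lambda_v=p_v/(1-p_v)\leq\frac{10}9p_v$ and $\lambda=p/(1-p)$. Fix an $m$-set $M\subset[n]\setminus R$ and put
\[
W=\sum_{X\in\hk}\prod_{v\in X}\lambda_v=\frac{\mu_\bp(\hk)}{\prod_v(1-p_v)},\qquad\quad L=\sum_{v\notin M}\lambda_v>0.
\]

\begin{claim}\label{upper}
$W-(1+\lambda)^m\leq16^{k-2}e^{D/12}L$.
\end{claim}

\begin{proof}
Note that $\lambda_v\leq\lambda$ for all $v$. By \eqref{4-1}, the members of $\hk$ of size at least $k$ and the subsets of $M$ of size less than $k$ together contribute at most $(1+\lambda)^m$ to $W$. Any other member of $\hk$ consists of a vertex outside $M$ and at most $k-2$ further vertices. By \eqref{4-2}, we have $\Lambda:=\sum_v\lambda_v\leq\frac43D$. So these members contribute at most
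\[
L\sum_{j=0}^{k-2}\frac{\Lambda^j}{j!}\leq16^{k-2}e^{\Lambda/16}L\leq16^{k-2}e^{D/12}L.\qedhere
\]
\end{proof}

\begin{claim}\label{lower}
$W-(1+\lambda)^m\geq\dfrac{e^{D/2}L}{2^{k+1}(1+D)}$.
\end{claim}

\begin{proof}
For each $i$, our vector $\bp$ is coordinatewise at most the vector in Lemma \ref{tame}. As $\hg_i$ is a down-set, the bound \eqref{3-1} holds for $\mu_\bp(\hg_i)$. The product of these $r$ bounds consists of $S$ factors, each of the form $1-p/2$ or $(1-\tau^2)(1+2^{-k}\tau^2)$ with $\tau\leq p$. Every $v\in R$ accounts for one factor $(1-p_v)(1+2^{-k}p_v)$. Each of the other $S-|R|=N-m$ factors is at least $1-p/2$. By Theorem \ref{harris},
\[
W\geq(1+\lambda)^m\left(\frac{1-p/2}{1-p}\right)^{N-m}\prod_{v\in R}(1+2^{-k}p_v)\geq(1+\lambda)^me^z,
\]
where
\[
z=\frac{(N-m)p}2+\frac23\cdot2^{-k}\sum_{v\in R}p_v.
\]
We have $2^{-k-1}L\leq z\leq D$ and $(1+\lambda)^me^z\geq e^{mp+z}\geq e^{D/2}$. The claim now follows from $e^z-1\geq e^zz/(1+z)$.
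\end{proof}

Comparing the two claims and using $k\leq D/10$, we obtain
\[
e^{5D/12}\leq\frac{1+D}{128}\,32^k\leq\frac{1+D}{128}\,e^{0.35D}.
\]
This says that $e^{D/15}\leq(1+D)/128$, which is false.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main-1} and \ref{main-2}]
In both theorems $m=n-S\geq10k/p_0$. We fix $m$, $k$ and $s$, and use induction on $S$. Families with $s_i=0$ are empty and can be discarded. In particular the case $S=0$ is trivial.

Let $S\geq1$. If $\nu(\hf_i(\bar v))=s_i$ for all $i$ and $v$, then \eqref{1-1} holds strictly by Lemma \ref{irred}. Otherwise $\nu(\hf_i(\bar v))\leq s_i-1$ for some $i$ and $v$. The induction hypothesis applies to $\hf_1(\bar v),\ldots,\hf_r(\bar v)$ on $[n]-v$, and gives
\[
|\hf_1\cup\cdots\cup\hf_r|\leq\binom{n-1}{k-1}+\binom{n-1}k-\binom mk=\binom nk-\binom mk.
\]
In case of equality, the union contains all $k$-sets through $v$, and its other edges form a copy of $\he(n-1,k,S-1)$. Hence it is a copy of $\he(n,k,S)$.
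\end{proof}

\section{The multichromatic number for small remainders}

In this section and the next, $\hf_1,\ldots,\hf_N\subset\binom{[n]}k$ are intersecting families, called colors, and every $k$-set belongs to at least $qk-d$ of them, where $0\leq d<k$. The Erd\H{o}s--Ko--Rado Theorem gives
\begin{align}\label{5-1}
N\geq(qk-d)n/k.
\end{align}
A color \emph{appears} on $P\subset[n]$ if it has an edge inside $P$. It is \emph{non-trivial} on $P$ if it appears on $P$ and its edges inside $P$ have no common vertex. No color appears on two disjoint sets.

The next lemma plays the role of reducibility. It shows that if few colors are non-trivial on $P$, then $P$ can be reduced to a single $k$-set, losing $q$ colors with each vertex.

\begin{lem}\label{peel}
If $|P|\geq k$ and fewer than $k-d$ colors are non-trivial on $P$, then at least $q|P|-d$ colors appear on $P$.
\end{lem}

\begin{proof}
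Assign each of the other colors appearing on $P$ to a common vertex of its edges inside $P$. Let $h(v)$ be the number of colors assigned to $v$, and let $X$ consist of $k$ vertices of $P$ with the smallest values of $h$. A color containing $X$ is either non-trivial on $P$ or assigned to a vertex of $X$. Hence
\[
\sum_{v\in X}h(v)>(qk-d)-(k-d)=(q-1)k.
\]
So $h(v)\geq q$ for some $v\in X$, and therefore for all $v\in P\setminus X$. The colors assigned to $P\setminus X$ do not contain $X$. Thus at least $(qk-d)+q(|P|-k)$ colors appear on $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-3}]
The upper bound is Stahl's. The lower bound is clear for $n=2k$, and follows from \eqref{5-1} for $d=0$. So let $n>2k$ and $1\leq d\leq k/50$, and suppose that $N<qn-2d$. Adding empty colors, we may assume $N=qn-2d-1$. We shall find a partition $[n]=P\cup Q$ such that Lemma \ref{peel} applies to both parts. This gives $N\geq qn-2d$, a contradiction.

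We construct sets $[n]=V_0\supset V_1\supset\cdots\supset V_J$. At stage $j$, exactly $q|V_j|-2d-1$ colors are active and the others are retired. Put $y_j=|V_j|/k$. For an active color $i$, let $c_i$, $b_i$ and $\delta_i$ be as in Lemma \ref{stab} for the $k$-graph $\hf_i\cap\binom{V_j}k$ on $V_j$. We call $c_i$ the center of $i$.

If $y_j\leq12$, we put $J=j$ and $K_j=1$, retire all active colors, and stop. If $y_j>12$, we put $K_j=\lfloor y_j/3\rfloor\geq4$ and choose a set $Z\subset V_j$ of size $\lfloor|V_j|/2\rfloor$. We then retire $q|Z|$ active colors with $c_i\in Z$ and $b_i\leq\frac18$, and put $V_{j+1}=V_j\setminus Z$. Note that $y_j>6$ for $j\geq1$.

A color $i$ retired at stage $j$ keeps its $c_i$ and $b_i$, and receives the weight $w_i=b_i^{K_j}$. By Lemma \ref{power} (ii), a uniformly random $Y\subset V_j-c_i$ of any given size at least $K_j(k-1)$ satisfies
\begin{align}\label{5-2}
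\Pr[Y+c_i\notin\hf_i\up]\leq w_i.
\end{align}

\begin{claim}\label{density}
If color $i$ is retired at stage $j$ and $l>j$, then $\hf_i$ contains a proportion at most $2w_i$ of the $k$-subsets of $V_l$.
\end{claim}

\begin{proof}
Take $Y$ as in \eqref{5-2} of size $K_j(k-1)\leq(|V_j|-1)/3$. By Markov's inequality, with probability at least $\frac12$ we have $|V_l\setminus Y|\geq|V_l|/3\geq k$. In that event choose a uniformly random $k$-set $X\subset V_l\setminus Y$. By symmetry, $X$ is then uniform in $\binom{V_l}k$. As $c_i\notin V_l$, the sets $X$ and $Y+c_i$ are disjoint. So $X\in\hf_i$ implies $Y+c_i\notin\hf_i\up$, and \eqref{5-2} gives the claim.
\end{proof}

\begin{claim}\label{weights}
Every stage can be carried out, and $\sum_{i=1}^Nw_i\leq20d$.
\end{claim}

\begin{proof}
We show by induction that each stage $j$ with $y_j>12$ can be carried out, and that it retires colors of total weight at most $4.8(K_j+1)8^{1-K_j}d$. The numbers $K_j$ strictly decrease. Hence the colors retired before any given stage $j$ have total weight at most
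\[
4.8d\sum_{K\geq4}(K+1)8^{1-K}<\frac d{10}.
\]

Write $y=y_j$. An active color contains a proportion $(1-\delta_i)/y$ of the $k$-subsets of $V_j$. Averaging over these sets and using Claim \ref{density}, we get
\[
\sum_{i\text{ active}}\delta_i\leq q|V_j|-2d-y(qk-d-\varepsilon)=y(d+\varepsilon)-2d,
\]
where $\varepsilon=0$ for $j=0$ and $\varepsilon=d/5$ otherwise. For $y\geq6$, Lemma \ref{stab} now gives
\begin{align}\label{5-3}
\sum_{i\text{ active}}b_i\leq\frac{(1.2y-2)y^2}{(y-1)(y-2)}\,d\leq1.6yd.
\end{align}
If $y<6$, then $j=0$, and the sum is at most $\frac{y^2}{y-1}d\leq7.2d$. So the last stage retires weight at most $19.2d$.

Now let $y>12$, and call an active color good if $b_i\leq\frac18$. By \eqref{5-3}, at most $12.8yd\leq0.256|V_j|$ active colors are not good. So at least $(q-\frac12)|V_j|$ are good. Let $Z$ consist of the $\lfloor|V_j|/2\rfloor$ vertices that are centers of the most good colors. If fewer than $q|Z|$ good colors had their center in $Z$, then each vertex of $V_j\setminus Z$ would be the center of at most $q-1$ good colors. There would then be fewer than $(q-\frac12)|V_j|$ good colors in all. So the stage can be carried out. By \eqref{5-3} it retires weight at most $8^{1-K_j}\cdot1.6yd$, and $y<3(K_j+1)$ completes the induction.
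\end{proof}

Let $P$ be a uniformly random $\lfloor n/2\rfloor$-subset of $[n]$ and $Q=[n]\setminus P$. Let $B$ be the event that $|P\cap V_j|\geq K_jk$ and $|Q\cap V_j|\geq K_jk$ for all $j\leq J$.

If $J=0$, then $B$ always holds. Otherwise $K_jk\leq|V_j|/3$ and $|V_j|>300\cdot2^{J-j}$ for all $j$. The variable $|P\cap V_j|$ has mean within $\frac12$ of $|V_j|/2$ and variance at most $|V_j|/4$. By Chebyshev's inequality, the condition for $j$ fails with probability at most $13/|V_j|$. In both cases $\Pr[B]\geq0.9$.

Suppose that color $i$, retired at stage $j$, is non-trivial on $P$. Then it has an edge in $P-c_i$, and so $(Q\cap V_j)+c_i\notin\hf_i\up$. Given its size, $(Q\cap V_j)-c_i$ is a uniformly random subset of $V_j-c_i$, and on $B$ this size is at least $K_j(k-1)$. By \eqref{5-2},
\[
\Pr[B\text{ holds and color } i\text{ is non-trivial on }P]\leq w_i.
\]
The same bound holds for $Q$. By Claim \ref{weights}, for some partition the numbers of non-trivial colors on $P$ and on $Q$ add up to at most $40d/0.9<45d<k-d$. This is the required partition.
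\end{proof}

\section{The multichromatic number for arbitrary remainders}

In this section we deduce Theorem \ref{main-4} from Theorem \ref{main-3} by passing to sets of a larger size.

\begin{lem}\label{scale}
Let $k\geq3$ and $l=5\cdot10^7k$. At least $ql-l/50$ colors appear on every $l$-set $V\subset[n]$.
\end{lem}

\begin{proof}
Suppose not. Restrict the colors to $V$, discard the empty ones, and define $\delta_i$ and $b_i$ as in Lemma \ref{stab}. There are fewer than $ql$ colors, and each $k$-set lies in more than $(q-1)k$ of them. Hence $\sum\delta_i\leq l$, and so $\sum b_i\leq1.01l$.

Let $p=1000k/l=2\cdot10^{-5}$ and let $X$ be a $p$-random subset of $V$. For each color we choose a center $c_i$ and put $a_i=\Pr[X-c_i\in\hf_i\up]$.

There are at most $2.02l$ colors with $b_i>\frac12$. For each of them, Lemma \ref{center} provides a center with $a_i\leq3p^2$; any vertex will do if $\mu_p(\hf_i\up)\leq3p^2$.

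If $b_i\leq\frac12$, let $c_i$ be a vertex of maximum degree. When $X-c_i\in\hf_i\up$, the set $V\setminus(X+c_i)$ contains no member of $\hf_i(c_i)$. By Lemma \ref{power} (ii),
\[
a_i\leq b_i^{100}+\Pr[|X|>l/2]\leq b_i^{100}+(4p)^{l/2}\leq b_i^{100}+\tfrac12p^k.
\]
Since either $a_i=0$ or $a_i\geq p^k$, we infer $a_i\leq2b_i^{100}\leq2^{-98}b_i$. Altogether
\begin{align}\label{6-1}
\sum_ia_i\leq7p^2l=0.14k.
\end{align}

Let $h(v)$ be the number of colors with center $v$, and let $U$ consist of $l/100$ vertices with the smallest values of $h$. The set $X'=X\cap U$ has expected size $10k$, so $\Pr[|X'|<k]\leq e^{-4k}$ by Chernoff's bound. Also $\Pr[X'-c_i\in\hf_i\up]\leq a_i$.

\medskip
Case 1. $h(v)\leq q-1$ for all $v\in U$.

By Theorem \ref{harris} and \eqref{6-1}, the probability that $X'-c_i\notin\hf_i\up$ for all $i$ is at least $\prod(1-a_i)\geq e^{-0.28k}>e^{-4k}$. So some such $X'$ contains a $k$-set $F$. Every color containing $F$ has its center in $F$. Hence $F$ lies in at most $(q-1)k$ colors, a contradiction.

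\medskip
Case 2. $h(v)\geq q$ for some $v\in U$.

Then $h\geq q$ on $V\setminus U$, and so $\sum_{v\in U}h(v)<q|U|-l/50=(q-2)|U|$. Let $F$ be a uniformly random $k$-subset of $U$. We can generate $F$ by conditioning on $|X'|\geq k$, an event of probability at least $\frac12$, and choosing $F$ inside $X'$. Thus $\Pr[F\in\hf_i,\ c_i\notin F]\leq2a_i$. By \eqref{6-1}, the expected number of colors containing $F$ is at most $(q-2)k+0.28k$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-4}]
By \cite{S98} we may assume $k\geq3$. Let $l=5\cdot10^7k$. If $n<2l$, then \eqref{5-1} gives $N>qn-n>qn-10^8k$.

Let $n\geq2l$. The families $\hf_i\up\cap\binom{[n]}l$ are intersecting, and by Lemma \ref{scale} they cover every $l$-set at least $ql-l/50$ times. Theorem \ref{main-3}, with $l$ in place of $k$ and $l/50$ in place of $d$, yields $N\geq qn-l/25\geq qn-10^8k$.
\end{proof}

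\end{document}
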